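\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb C}\newcommand{\HH}{\mathbb H}\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ad}{\mathbb A}\newcommand{\cA}{\mathcal A}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cO}{\mathcal O}
\newcommand{\Hyp}{\mathrm{Hyp}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}\newcommand{\tL}{\widetilde\Lambda}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}\newtheorem{Rem}[Thm]{Remark}

\title[Hyperelliptic Shimura subvarieties in genus 3]{The Shimura subvarieties of the hyperelliptic locus in genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
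We determine all Kuga subvarieties of positive dimension that are generically contained in the locus of hyperelliptic Jacobians of genus~3. Apart from a Picard modular surface and the curves on it, there are exactly four, and they are Shimura curves. Two of them have cusps. The other two are complete, and belong to the quaternion algebras of discriminants 6 and 15.

The main tool is a criterion for a theta constant to vanish on a complete Kuga curve, where no Fourier--Jacobi expansion is available.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cA_g$ be the moduli space of complex principally polarized abelian varieties (ppav) of dimension $g$. A \emph{Kuga subvariety} of $\cA_g$ is an irreducible totally geodesic algebraic subvariety, and it is a \emph{Shimura subvariety} if it contains a CM point. The Coleman--Oort conjecture predicts that for large $g$ no Shimura subvariety of positive dimension lies generically in the locus of Jacobians. See \cite{MO} for a survey, and \cite{Chen} for a recently announced proof for $g\ge1000$. For hyperelliptic Jacobians the statement holds for $g\ge8$, by work of Lu and Zuo \cite{LZ} and of Moonen \cite{Mo2}.

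In low genus such subvarieties exist, and the problem is to list them. We do this for the locus $\Hyp_3$ of Jacobians of smooth hyperelliptic curves of genus~3. Call a Kuga subvariety of $\cA_3$ \emph{hyperelliptic} if it has positive dimension and its generic point lies in $\Hyp_3$. The classical example is the Picard modular surface $\cP$ for $\QQ(i)$, swept out by the Jacobians of the curves
$$y^2=x(x^2-1)(x^2-a)(x^2-b);$$
see \cite{Mo1}. Grushevsky and M\"oller \cite{GM} constructed infinitely many non-complete hyperelliptic Shimura curves, which all lie on $\cP$, and studied the possible degenerations of any others. Frediani and Pirola \cite{FP} bounded the dimension of totally geodesic germs in $\Hyp_3$ by~3. Neither result restricts the complete curves.

Our main result is the full classification.

\begin{Thm}\label{thm:main}
Exactly four hyperelliptic Kuga subvarieties of $\cA_3$ are not contained in $\cP$. They are the Shimura curves $C_1,\dots,C_4$ of Theorem~\ref{thm:ex}.
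\end{Thm}

To describe them, we write $\theta_2,\theta_3,\theta_4$ for Jacobi's theta constants.

\begin{Thm}\label{thm:ex}
There are hyperelliptic Shimura curves $C_1,\dots,C_4$, not contained in $\cP$, as follows.
\begin{enumerate}
\item The non-complete curves $C_1$ and $C_2$ have period matrices
$$\begin{pmatrix}3t+\frac23&2t&2t+\frac23\\[2pt] 2t&3t-\frac16&2t-\frac23\\[2pt] 2t+\frac23&2t-\frac23&4t\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}t+\frac12&0&\frac14\\[2pt] 0&t&\frac14\\[2pt] \frac14&\frac14&\frac\tau4\end{pmatrix},$$
where $t\in\HH$, and $\tau\in\HH$ is any zero of $\theta_2+\theta_3+\theta_4$.
\item The curves $C_3$ and $C_4$ are complete. Their members contain a fixed elliptic curve, of degree $4$ and with $j=1728$ for $C_3$, and of degree $5$ and with $j=255^3$ for $C_4$. The complementary surface has multiplication by the quaternion algebra of discriminant $6$ and $15$, respectively.
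\end{enumerate}
\end{Thm}

Pila and Tsimerman \cite{PT} proved that the Zariski closure of a set of CM points of $\cA_3$ is a finite union of Shimura subvarieties. They also proved that the maximal algebraic subsets of the preimage in $\HH_3$ of a subvariety of $\cA_3$ project to Kuga subvarieties. Totally geodesic complex submanifolds of $\HH_3$ are algebraic, so we obtain the following.

\begin{Cor}
The set $\cP\cup C_1\cup\dots\cup C_4$ contains all but finitely many CM points of $\Hyp_3$. It also contains every germ of a totally geodesic complex submanifold of $\cA_3$ of positive dimension that lies in $\Hyp_3$.
\end{Cor}

\begin{Rem}
The curve $C_1$ has torus rank 3. It is therefore an exception to \cite[Theorem~1.1]{GM}, which allows only degenerations of type $\sigma_{1+1}$. The argument given there for the cone $\sigma_{C_4}$ considers one of the four terms that follow the lowest one, and these terms can cancel; see \eqref{eq:oct}.
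\end{Rem}

\begin{Rem}
For non-complete curves we follow the degeneration method of \cite{GM}. For complete curves we use the inner product formula of Rallis \cite{Ra}. Its use for theta lifts to quaternion algebras is well known (see for example \cite{Chan}). We need it for one prescribed vector at arbitrary level, and the additional work is at the split primes.
\end{Rem}

\subsection*{Outline of the paper}
Section~\ref{sec:back} contains the notation and first reductions. Sections~\ref{sec:r3} and~\ref{sec:r2} treat torus ranks 3 and 2, and as a consequence the subvarieties of dimension at least two. In Section~\ref{sec:crit} we show that a theta constant can vanish on a complete curve only because of a relation coming from roots of unity. We construct $C_3$ and $C_4$ in Section~\ref{sec:ex}, and prove in Section~\ref{sec:non} that the list is complete.

\section{Background and notation}\label{sec:back}

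Put $e(z)=\exp(2\pi iz)$ and $\zeta=e(1/3)$. We write $\theta_j(z;\tau)$ for Jacobi's theta functions, with $\theta_1$ odd, and set $\lambda(\tau)=\theta_2^4/\theta_3^4$, $\chi_4=(\frac{-4}{\cdot})$ and $\chi_8=(\frac2\cdot)$. The theta constant with characteristic $[\eps;\delta]$ is
$$\sum_{x\in\ZZ^3+\eps/2}e\bigl(x^T\tau x/2+x\cdot\delta/2\bigr).$$
A ppav lies in $\Hyp_3$ if and only if it is indecomposable and an even theta constant vanishes. By the Torelli theorem, an indecomposable ppav lies on $\cP$ if and only if it has an automorphism with square $-1$. The generic member of $\cP$ has endomorphism algebra $\QQ(i)$.

\begin{Lemma}\label{le:types}
Let $S\subset\cA_3$ be a Kuga subvariety of positive dimension. Then either the non-complete Kuga curves on $S$ are Zariski dense in it, or $S$ is a complete curve. In the second case its members are isogenous to $A\times E$, where $E$ is a fixed elliptic curve and $A$ has multiplication by an indefinite quaternion division algebra $B$ over $\QQ$.
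\end{Lemma}
\begin{proof}
The monodromy group $G$ of $S$ is normal in the generic Hodge group. By the list of Hodge groups in \cite{MZ}, each $\QQ$-simple factor of $G$ is $\SL_2$ over a totally real field, $\mathrm{Sp}_4$, $\mathrm{Sp}_6$, the special unitary group of a ternary Hermitian form of signature $(2,1)$, or $\SL_1(B)$ acting on a surface. All but the last give rise to a modular curve on $S$, whose translates under $G(\QQ)$ are dense.
\end{proof}

The next lemma is due to Xiao; see \cite[Section~5]{GM}. We recall Pirola's argument \cite{Pi}.

\begin{Lemma}\label{le:r1}
The fixed part of a hyperelliptic Kuga curve has dimension at most one.
\end{Lemma}
\begin{proof}
Otherwise the curves map to a fixed abelian surface, and their images generate it. If a Weierstrass point is sent to $0$, the images in the Kummer surface are rational, and so do not move. Thus all our curves cover one fixed curve of genus at least two, and the family is isotrivial.
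\end{proof}

By \cite[Lemma~4.3]{GM}, a non-complete Kuga curve of torus rank $r$ has a lift $\tau(t)=tH+M$. Here $H$ is a positive definite rational $r\times r$ block completed by zeros, and $M$ is constant, with rational entries if $r=3$. Suppose that the curve is hyperelliptic, so that $r\ge2$, and let $[\eps;\delta]$ be the vanishing characteristic. The lowest order term in $e(t)$ comes from the shortest vectors for $H$ in $\ZZ^r+\eps/2$. These are the vertices of a centrally symmetric Delaunay cell, which is a point, a segment, a rectangle, a rectangular box or an octahedron.

\begin{Lemma}\label{le:cell}
The cell is an octahedron if $r=3$, and a rectangle if $r=2$.
\end{Lemma}
\begin{proof}
For a point, and for a segment with $r=3$, the lowest coefficient is visibly non-zero. For a box, $H$ is diagonal and the coefficient is twice a sum of four roots of unity. These must cancel in pairs. After permuting coordinates this gives $e(M_{12})=e(M_{13})=1$, so the ppav is decomposable.

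For a rectangle with $r=3$, take its sides as the first two basis vectors. Then $H_{12}=0$, and the lowest coefficient vanishes only if $M_{12}\in\ZZ$. For a segment with $r=2$, take it as the first basis vector, and give the abelian coordinate the index~2. The lowest coefficient is a theta function of genus one evaluated at $\tau_{12}/2$, so $\tau_{12}\in\ZZ+\ZZ\tau_{22}$. In both cases we may assume $\tau_{12}=0$, and the theta constant is then
$$\sum_{k\in\ZZ}(-1)^{k\delta_3}e(k^2\tau_{33}/2)\,\theta_1(k\tau_{13};\tau_{11})\,\theta_1(k\tau_{23};\tau_{22}).$$
We may also assume $H_{i3}=h_iH_{ii}$ with $0\le h_i\le\frac12$ for $i=1,2$. Put $D=H_{33}-\sum H_{ii}h_i^2$. The order of the $k$-th term in $e(t/2)$ is at least
$$o_k=k^2D+\textstyle\sum H_{ii}\operatorname{dist}(kh_i,\ZZ+\frac12)^2.$$
The shortest vectors have $k=0$, so $o_1>o_0$. This gives $2D>\sum H_{ii}h_i$. Hence $o_k-o_1\ge(k^2-1)D-(k-1)\sum H_{ii}h_i>0$ for $k\ge2$. The term with $k=0$ is zero. The terms with $k=\pm1$ are equal, and have order exactly $o_1$ unless $\tau_{i3}\in\ZZ+\ZZ\tau_{ii}$ for some $i$. In that case the ppav is decomposable.
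\end{proof}

\section{Kuga curves of torus rank 3}\label{sec:r3}

\begin{Prop}\label{pr:r3}
A hyperelliptic Kuga curve of torus rank $3$ equals $C_1$.
\end{Prop}
\begin{proof}
An octahedral cell occurs only for the cone $\sigma_{C_4}$ of \cite{GM}. So we may let $x$ run over the vectors of $(\ZZ+\frac12)^4$ with sum zero, and assume $H=\sum h_ix_i^2$ with $0<h_1\le\dots\le h_4$. An integral translation makes $\delta=0$. Expand $M$ in the basis $x_i^2$, $(x_1+x_3)^2$, $(x_1+x_4)^2$. The lowest coefficient is twice a sum of three roots of unity. As it vanishes, the theta constant is a non-zero multiple of
\begin{equation}\label{eq:sum}
\sum_x\zeta^{(x_1-x_2)(x_3-x_4)}\prod_iT_i^{(4x_i^2-1)/8}.
\end{equation}
Here $T_i$ is $e(h_it)$ times a root of unity, and in this proof $\zeta$ may be either primitive cube root of unity. Up to terms of degree at least five, half of \eqref{eq:sum} equals
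\begin{equation}\label{eq:oct}
\sum T_i+2U+3T_1T_2T_3T_4+\sum_{i\ne j}T_i^3T_j,
\end{equation}
where $U=T_1T_2+T_3T_4+\zeta^2(T_1T_3+T_2T_4)+\zeta(T_1T_4+T_2T_3)$. In particular $h_1=h_2$.

Suppose $h_1=h_4$, and let $s_k$ be the elementary symmetric functions of the $T_i$. Each homogeneous part of \eqref{eq:oct} vanishes. This gives in turn $s_1=0$, $s_2^2+12s_4=0$ and $7s_4-2s_2^2=0$, contradicting $s_4\neq0$.

Suppose $h_1=h_3<h_4$, so that $T_1+T_2+T_3=0$. If $T_2=\zeta T_1$, the lowest remaining terms are $T_4+6\zeta T_1^2$, which cannot cancel. If $T_2=\zeta^2T_1$, the substitution $(x_1,x_2,x_3)\mapsto(x_2,x_3,x_1)$ multiplies each term of \eqref{eq:sum} with $x_4=\pm\frac12$ by $\zeta$. These terms therefore sum to zero, and $T_4$ is left as the unique lowest term.

Hence $h_2<h_3$ and $T_2=-T_1$. The term $-2T_1^2$ can only cancel against $T_3+T_4$, which forces $T_3=T_4=T_1^2$. Exchanging $x_3$ and $x_4$ conjugates $\zeta$, so there is only one curve. In the coordinates $x_1,x_2,x_3$ it is $C_1$.
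\end{proof}

\begin{Prop}\label{pr:C1}
The curve $C_1$ is hyperelliptic.
\end{Prop}
\begin{proof}
The lattice $(\ZZ^3,H)$ is indecomposable, hence so is the generic member of $C_1$. Put $a=x_1+x_2$, $u=x_1-x_2$, $w=x_3-x_4$ and $R=T_1^2$. Then \eqref{eq:sum} becomes
$$\sum_{u\equiv w\not\equiv a\ (2)}\zeta^{uw}\chi_8(a-u)R^{(3a^2+u^2+2w^2-3)/8}.$$
By the symmetry $w\mapsto-w$ this is $S_1-3S_2+3S_3$, where $S_1$ is the sum without the factor $\zeta^{uw}$, and $S_2$ and $S_3$ are its parts with $u\equiv w$ and $u\equiv w\equiv0$ modulo~3.

Let $F(R)=\sum_{n\in\ZZ}R^{n^2}$, $G(R)=\sum_{n\ge0}R^{n(n+1)/2}$ and $f(R)=\prod(1-R^n)^3$. We have
\begin{align*}
2F(-R^6)G(-R)G(R^2)+G(-R^3)F(-R^2)F(R)&=3f(R^3),\\
F(-R)F(-R^2)G(-R)&=f(R),\\
G(-R)F(-R^6)F(R^3)-2R\,F(-R^2)G(-R^3)G(R^6)&=f(R).
\end{align*}
Indeed, after multiplication by $R^{3/8}$ or $R^{1/8}$, the terms of each line are holomorphic eta quotients of weight $3/2$ on $\Gamma_0(12)$ with a common multiplier. A non-zero such form has three zeros in total, so it suffices to compare the coefficients of $1,R,R^2$.

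Splitting by the parity of $w$ shows that $S_1$ is twice the first line, and that $S_3$ is twice the third line evaluated at $R^3$. The substitution $(u,w)\mapsto(u+2w,u-w)$ shows that $S_2$ is four times the second line evaluated at $R^3$. The total is $(6-12+6)f(R^3)=0$.
\end{proof}

\section{Kuga curves of torus rank 2}\label{sec:r2}

\begin{Prop}\label{pr:C2}
The curve $C_2$ is hyperelliptic, does not depend on the choice of $\tau$, and is stable under complex conjugation. Its fixed part has $j=-3375$.
\end{Prop}
\begin{proof}
The theta constant with characteristic $[110;000]$ is $\sum_ne(n^2\tau/8)F_n$, where $F_n=\theta_2(\frac n4;t+\frac12)\theta_2(\frac n4;t)$. For odd $k$ and $n$ we have
\begin{equation}\label{eq:cos}
\sqrt2\cos(\pi kn/4)=\chi_8(n)\,e\bigl((k^2-1)/16\bigr).
\end{equation}
It follows that $F_n$ is $F_0$, $F_0/2$ or $0$ for $n\equiv0$, $\pm1$ or $2$ modulo~4. So the sum is $\frac12F_0\cdot(\theta_2+\theta_3+\theta_4)(\tau)=0$. Since $\frac14\notin\ZZ+\ZZ\frac\tau4$, the semiabelian limit as $t\to i\infty$ has no polarized splitting. The generic member is thus indecomposable.

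The map $(\theta_2:\theta_3:\theta_4)$ identifies $\Gamma(4,8)\backslash\HH$ with the Fermat quartic minus the coordinate lines. Our equation has two solutions there, given by $s^2+s+2=0$ for $s=\theta_2/\theta_3$. The fixed part $\CC/(\ZZ+\ZZ\tau)$ has degree~4, so the curve depends only on $s$. From $\lambda=s^4$ we get $j=-3375$.

The two solutions are exchanged both by complex conjugation and by $\tau\mapsto-1/\tau$. Finally, $z\mapsto(\frac{z_2-z_1}{4t},\frac{z_1+z_2}{4t},-\frac{z_3}\tau)$ identifies the lattices and Hermitian forms for the parameters $(t,\tau)$ and $(-\frac1{8t},-\frac1\tau)$.
\end{proof}

\begin{Prop}\label{pr:r2}
A hyperelliptic Kuga curve of torus rank $2$ lies on $\cP$ or equals $C_2$.
\end{Prop}
\begin{proof}
By Lemma~\ref{le:cell} we may assume $H=\operatorname{diag}(h_1,h_2,0)$ with $h_1\le h_2$, and $\eps_1=\eps_2=1$. Let $E=\CC/(\ZZ+\ZZ\tau_{33})$. Changing $\tau_{13}$ by a period, we arrange $\eps_3=\delta_3=1$. Write $\tau_{13}=P+Q$ and $\tau_{23}=P-Q$. These give torsion points $P,Q$ of $E$ by \cite[Corollary~4.4]{GM}.

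For $m+n$ odd, the coefficient belonging to $(x_1,x_2)=(\frac{m+n}2,\frac{m-n}2)$ is $\chi_4(m+n)W(m,n)$. Here $W(m,n)$ is $\sigma(mP+nQ)$ times a constant and the exponential of a quadratic form in $m,n$. The lowest term gives $W(1,0)=-W(0,1)$. If one of $P,Q,P\pm Q$ is zero on $E$, this equation makes the ppav decomposable. So none is zero.

Rescaling and shifting $t$, we normalize $W(1,0)=1$ and $W(1,1)W(1,-1)=2$. The function $W$ is an elliptic net \cite{St}. For suitable Weierstrass coordinates $X,Y$ on $E$,
\begin{align*}
W(x+y)W(x-y)&=(X(y)-X(x))W(x)^2W(y)^2,\\
W(2x)&=Y(x)W(x)^4,
\end{align*}
where $(m,n)$ also denotes the point $mP+nQ$. We may take $P=(-1,b-a)$ and $Q=(1,b+a)$ on
$$Y^2=4X^3+cX^2+(2ab-4)X+a^2+b^2-c.$$
Then $\xi:=X(P+Q)=(a^2-c)/4$. With $\kappa=W(1,1)^2$, the two formulas give
\begin{align*}
W(2,1)+W(1,2)&=\kappa(1+\xi)+\kappa(1-\xi)=2\kappa,\\
W(3,0)+W(0,3)&=4c-6(a^2+b^2),\\
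W(3,2)+W(2,3)&=2\kappa^3(\xi^2+a^2\xi+ab-1).
\end{align*}
The coefficient at $(m,-n)$ arises from the one at $(m,n)$ by the substitution $(a,b,\kappa)\mapsto(-b,-a,4/\kappa)$.

If $h_1<h_2$, the second term of the theta constant has coefficient $-4\kappa\ne0$. So $h_1=h_2$, and the terms are ordered by $m^2+n^2$. The orders 5, 9 and 13 give in turn
$$\kappa^2=-4,\qquad c=\tfrac32(a^2+b^2),\qquad a^4=b^4.$$
The equations of orders 1 and 5 determine $\tau_{12}$ and $\tau_{11}-\tau_{22}$ modulo $\ZZ$. Thus the triple $(E,P,Q)$ determines the Kuga curve.

If $a^2=-b^2$, then $c=0$. So $j(E)=1728$ and, possibly after exchanging the first two coordinates, $Q=iP$. This triple is realized by the curve
$$\begin{pmatrix}t+iu^2&u^2/2&iu\\u^2/2&t&u\\iu&u&i\end{pmatrix},\qquad u=(1-i)P-1,$$
on which the theta constant $[110;110]$ vanishes by \cite[Section~7]{GM}. The linear map sending the standard basis to $-e_2$, $e_1$ and the third column is an automorphism with square $-1$. So this curve lies on $\cP$.

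Otherwise we may assume $a=b\ne0$, exchanging $P$ and $Q$ if necessary. Then
$$W(4,1)=(2-a^2)^4,\qquad W(1,4)=-8a^2(3a^4+4)-(4-a^4)^2,$$
and the order 17 gives $a^4-a^2+2=0$. This leaves two complex conjugate triples. By Proposition~\ref{pr:C2}, the curve $C_2$ does not lie on $\cP$, so it realizes one of them, and hence both.
\end{proof}

Together with Lemmas~\ref{le:types} and~\ref{le:r1}, these propositions give the following.

\begin{Cor}\label{cor:dim2}
The only hyperelliptic Kuga subvariety of dimension at least two is $\cP$.
\end{Cor}

\section{Theta constants vanishing on complete Kuga curves}\label{sec:crit}

Let $C$ be a complete hyperelliptic Kuga curve, with members $J_t$ for $t\in\HH$. Let $A=A_t$ and $E$ be the complementary subvarieties of Lemma~\ref{le:types}, and let $d\ge2$ be the degree of $E$. The lattice $\Lambda=H_1(A,\ZZ)$ has type $(1,d)$, and $J_t$ is obtained by gluing along an isomorphism $\Lambda^\vee/\Lambda\cong E[d]$.

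Identify $V=\Lambda\otimes\QQ$ with $B$, with $G=\SL_1(B)$ acting from the left. The polarization is $\langle x,y\rangle=\operatorname{trd}(x\mu\bar y)$, where $\mu^2=-D<0$. The field $K=\QQ(\mu)$ acts from the right. Its norm one torus $T$ is the centralizer of $G$ in $\mathrm{Sp}(V)$ over $\QQ$. The form $q(x)=\langle x\mu,x\rangle$ is a multiple of the reduced norm, hence anisotropic.

We normalize all theta functions canonically \cite[\S3.2]{BL}, so that linear isometries act on them by substitution. Let $\vartheta$ be the even theta function with $\vartheta(0)=0$ along $C$. Let $L$ be its line bundle and $\alpha$ its semicharacter, and put $\psi=\vartheta|_A$.

\begin{Thm}\label{thm:crit}
We have $\sum_{\gamma\in\cO_K^\times}\gamma\psi=0$. In particular, $K$ is $\QQ(i)$ or $\QQ(\zeta)$.
\end{Thm}

Conversely, this relation plainly forces $\psi(0)=0$. The proof occupies the rest of the section.

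\subsection*{The Weil representation}
We refer to \cite{We,Mu} for the following setup. Let $\cS=\cS_\infty\otimes\cS_f$ be the smooth Heisenberg representation of $V(\Ad)$, with $\rho(x)\rho(y)=e(\langle x,y\rangle/2)\rho(x+y)$ for the standard character $e$ of $\Ad/\QQ$. Let $(\,,)$ be its inner product and $\Theta$ the theta functional. Poisson summation reads
\begin{equation}\label{eq:poisson}
\Theta(\varphi)\overline{\Theta(\varphi')}=\sum_{x\in V}(\rho(x)\varphi,\varphi').
\end{equation}
Let $\varphi_t\in\cS_\infty$ be the unit vacuum vector for $A_t$. The functions $x\mapsto\Theta(\rho(x)\varphi_t\otimes\varphi)$ on $V_\RR$ identify $H^0(A_t,L)$ with
$$\cS(\Lambda)=\{\varphi\in\cS_f:\rho(\lambda)\varphi=\alpha(\lambda)\varphi\text{ for }\lambda\in\Lambda\}=\textstyle\bigotimes_p\cS(\Lambda_p).$$
Up to a scalar, $\psi\in\cS(\Lambda)$ is independent of $t$, and $\Theta(\varphi_t\otimes\psi)=0$ for all $t$.

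Put $\epsilon_v=-1$ if $B$ ramifies at the place $v$, and $\epsilon_v=1$ otherwise. For $1\ne\gamma=a+b\mu\in T(\QQ_v)$ set $r=b/(4a-4)$ and
\begin{equation}\label{eq:weil}
\begin{aligned}
\omega_v(\gamma)&=\epsilon_v|N(1-\gamma)|_v\int_{V_v}\rho(\gamma y)\rho(-y)\,dy\\
&=\epsilon_v|N(1-\gamma)|_v^{-1}\int_{V_v}e(rq(x))\rho(x)\,dx,
\end{aligned}
\end{equation}
with self-dual measure. Here $N(1-\gamma)=4/(1+16Dr^2)$. This is the usual expression of a Weil operator by the Cayley transform. It is unitary and conjugates $\rho(x)$ into $\rho(\gamma x)$. Every non-zero multiple of $q$ has Weil index $\epsilon_v$, so a Gaussian integration shows that $\omega_v$ is a representation. Likewise $\omega_\infty$ fixes $\varphi_t$.

Unfolding the first integral by \eqref{eq:poisson} shows that $T(\QQ)$ fixes $\Theta$. So $T(\QQ)$ acts on theta functions by substitution. We write $\gamma\varphi$ for $\omega(\gamma)\varphi$.

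\subsection*{The elliptic curve}
We can vary $E$ while keeping $A_t$ and the gluing. By Lemma~\ref{le:r1},
\begin{equation}\label{eq:iso}
\text{$\vartheta(0)$ does not vanish identically in $t$ and $E$.}
\end{equation}
The tensor $\vartheta\in H^0(A,L)\otimes H^0(E,L)$ is non-degenerate, being invariant in a product of irreducible Heisenberg representations. Hence
$$f:E\to\PP(\cS(\Lambda)),\qquad u\mapsto[\vartheta(\cdot+u)|_A],$$
is the $E[d]$-equivariant map given by the complete linear system of $L|_E$. In particular $\psi\ne0$, and $f(0)=[\psi]$.

\begin{Lemma}\label{le:rigid}
The stabilizer of $[\psi]$ in $V$ is $\Lambda$. Every projective transformation that normalizes $E[d]$ and fixes $[\psi]$ is induced by an automorphism of $(E,0,L|_E)$.
\end{Lemma}
\begin{proof}
By \eqref{eq:iso}, the space of even sections on $A$ has dimension at least two. For $d=2$ this means $L|_E\cong\cO(2\cdot0)$, and for $d=3$ it means that $f(0)$ is not a flex. So $f^{-1}(f(0))=\{0\}$, which gives the first claim.

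For the second, we show that the orbit $f(E[d])$ determines $f$ up to automorphisms of $E$. For $d=2$ it is the branch locus. For $d=3$ it lies on a unique member of the Hesse pencil. For $d\ge4$, elliptic normal curves are cut out by quadrics, so two different ones share at most $2d<d^2$ points.
\end{proof}

\subsection*{The inner product formula}
Choose a finite set $S$ of primes, containing those that occur in $2dD\operatorname{disc}B$ and those with $\Lambda_p\mu\ne\Lambda_p$. Outside $S$, the vector $\psi$ is a product of lattice vectors. We call the remaining factor $\psi_S$.

If $p$ splits in $K$, the eigenspaces of $K$ give a polarization $V_p=X\oplus X^*$. On Schwartz functions on $X\cong\QQ_p^2$ we have
$$\rho(\xi,\eta)\varphi(x)=e(\eta\cdot(x+\xi/2))\varphi(x+\xi),\qquad \omega_p(t)\varphi(x)=|t|\varphi(tx),$$
for $t\in T(\QQ_p)=\QQ_p^\times$. For a unitary character $\chi$ of $T(\QQ_p)$, put
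$$Z_\chi\varphi(x)=\int_{\QQ_p}\varphi(tx)\chi(t)\,dt\qquad(x\ne0).$$
If $p$ does not split, let $Z_\chi$ be the projector $\int_{T(\QQ_p)}\chi(t)\omega_p(t)\,dt$. In both cases the integral of $(t\varphi,\varphi')\chi(t)$ over $T(\QQ_p)$ is a positive definite inner product of $Z_\chi\varphi$ and $Z_\chi\varphi'$. In the split case it is an integral over $\PP(X)$.

\begin{Prop}\label{pr:rallis}
For every character $\chi$ of $T(\Ad_f)/T(\QQ)$ unramified outside $S$, we have $\bigl(\bigotimes_{p\in S}Z_{\chi_p}\bigr)\psi_S=0$.
\end{Prop}
\begin{proof}
Let $\Phi(x)=(\rho(x)\varphi_t\otimes\psi,\varphi_t\otimes\psi)$. By \eqref{eq:poisson} and strong approximation, $\sum_{x\in V}\Phi(g^{-1}x)=0$ for all $g\in G(\Ad)$.

The group $G$ acts simply transitively on each quadric $q=n\ne0$. By unfolding, the average of the theta series over $G(\QQ)\backslash G(\Ad)$ is therefore $\Phi(0)$ plus a sum of invariant measures on these quadrics. As a distribution in $\Phi$ it is $O(q)(\Ad)$-invariant. Since $G$ is normal in $SO(q)$, the average over $O(q)$ vanishes too.

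As $q$ is anisotropic, the Siegel--Weil formula of Kudla and Rallis \cite{KR} says that the Eisenstein series on $\SL_2$ attached to $\Phi$ is holomorphic at the Siegel--Weil point, and that its value there is this average. Its terms are $\Phi(0)$ and $\int e(rq(x))\Phi(x)\,dx$ for $r\in\QQ$, weighted by a power of a height on $\PP^1(\QQ)$. By \eqref{eq:weil} we obtain
\begin{equation}\label{eq:eis}
\lim_{s\to0^+}\sum_{\gamma\in T(\QQ)}(\gamma\psi,\psi)\prod_p\nu_p(\gamma)^{-s}=0,\qquad\nu_p=\frac{\max(1,|r|_p)^2}{|1+16Dr^2|_p}.
\end{equation}
For $p\notin S$, formula \eqref{eq:weil} shows that the local matrix coefficient is $\nu_p^{-1}$. This equals $1$ for inert $p$, and $p^{-|\operatorname{ord}\gamma|}$ for split $p$.

Poisson summation on the compact group $T(\Ad_f)/T(\QQ)$ turns the sum in \eqref{eq:eis} into a positive multiple of the finite sum
$$\sum_\chi I(s,\chi)\,L^S(1+s,\chi_K),\qquad I(s,\chi)=\int_{T(\QQ_S)}(t\psi_S,\psi_S)\chi(t)\prod_{p\in S}\nu_p(t)^{-s}dt.$$
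Here $\chi_K(x)=\chi(x/\bar x)$. The function $I$ is holomorphic near $s=0$, and $I(0,\chi)$ is the squared norm of the vector in the statement.

For $\chi\ne1$ we have $\chi_K\ne1$. The value $L^S(1,\chi_K)$ is then finite and non-zero, and it is positive because the Euler factors are.

For $\chi=1$, let $p$ ramify in $B$. A Haar measure on $T(\QQ_p)$ is $|N(1-t)|\,dr$. By \eqref{eq:weil}, the integral of any matrix coefficient over $|r|\le p^n$ is $O(p^n\operatorname{vol}\{|q|\le p^{-n}\})=O(p^{-n})$. So $Z_1=0$ at $p$. There are at least two such primes, so $I(s,1)$ has a double zero and the trivial character contributes nothing. Now \eqref{eq:eis} forces $I(0,\chi)=0$ for all $\chi$.
\end{proof}

\subsection*{The split primes}
At a split prime $Z_\chi$ has a large kernel. We control it using $\langle\Lambda,\Lambda\rangle=\ZZ$.

\begin{Lemma}\label{le:split}
Let $p$ split in $K$, let $\varphi\in\cS(\Lambda_p)$, and put $\varphi_\chi(x)=\int_{\ZZ_p^\times}\varphi(tx)\chi(t)\,dt$. Suppose that $Z_\chi\varphi=0$ and $\varphi_\chi\ne0$. Then $p=2$ and $\chi=1$, and $\varphi_\chi$ is a multiple of $2\cdot1_M-1_{M/2}$ for a lattice $M\subset X$.
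\end{Lemma}
\begin{proof}
For $\lambda=(\xi,\eta)\in\Lambda_p$ write $\alpha(\lambda)=e(a(\lambda))$, and put
$$P_x(\lambda)=a(\lambda)-\eta\cdot(x+\xi/2)\in\QQ_p/\ZZ_p.$$
Then $\varphi(tx+t\xi)=e(t^2P_x(\lambda))\varphi(tx)$ for $t\in\ZZ_p$. With $z=\chi(p)$ and $F(x)=\int_{\ZZ_p}\varphi(tx)\chi(t)\,dt$, we get
\begin{equation}\label{eq:F}
\begin{gathered}
\varphi_\chi(x)=F(x)-\tfrac zpF(px),\\
F(x+\xi)=\int_{\ZZ_p}e(t^2P_x(\lambda))\varphi(tx)\chi(t)\,dt.
\end{gathered}
\end{equation}
The function $F$ is non-zero and locally constant, and it equals $Z_\chi\varphi=0$ for large $x$. Let $M$ be the lattice spanned by its support. The set $\Sigma=\operatorname{supp}F\setminus pM$ also spans $M$. Let $N$ be the projection of $\Lambda_p$ to $X$. We must show that $p=2$, $\chi=1$, and that $F$ is constant on $M$.

\emph{Claim. If $y\in\Sigma$, $x=y/p$, and $x+\ZZ_p\xi$ misses $M$, then $P_x(\lambda)=0$.}

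Suppose not. Multiplying $\lambda$ by a power of $p$, we may assume that $P(s)=P_x(s\lambda)=us^2+ws$ vanishes on $p\ZZ_p$ but not on $\ZZ_p$. It suffices to prove $\varphi_\chi(x)=0$, since then $F(y)=0$.

For odd $p$ we have $p^2P=0$, so $\varphi_\chi(x+s\xi)$ is independent of $s$ by \eqref{eq:F}. Averaging over $s\in\ZZ_p$ if $|u|\le1$, or over $s\in\ZZ_p^\times$ if $|u|=p^2$, shows that this constant is zero. If $|u|=p$, completing the square and averaging shows that the constant equals itself times a Gauss integral of modulus $p^{-1/2}$. So it is zero again.

For $p=2$ we have $8P=0$, so \eqref{eq:F} gives $e(P(s))\varphi_\chi(x)+c\,e(4P(s))+c'=0$ with constants $c,c'$. There are two values of $s$ at which $4P$ agrees and $P$ does not. This is clear if $4P=0$, and otherwise we take $s=1,3$. The claim follows.

We have $P_x(\lambda+\lambda')-P_x(\lambda)-P_x(\lambda')=-\eta\cdot\xi'$. So if $P_x$ vanishes identically, then
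\begin{equation}\label{eq:lin}
\eta\cdot N\subset\ZZ_p,\qquad P_w(\lambda)=\eta\cdot(x-w)\ \text{ for all }w,\qquad 2P_0=0.
\end{equation}

\emph{Case 1: $N\subset M$.} The claim gives $P_0(\lambda)=\eta\cdot y/p$ for all $y\in\Sigma$. If $P_0=0$, then $\eta\cdot M\subset p\ZZ_p$, contradicting $\langle\Lambda,\Lambda\rangle=\ZZ$. So $p=2$, and $\eta\cdot m/2=\ell(m)P_0(\lambda)$ for a linear form $\ell:M\to\ZZ/2$ equal to $1$ on $\Sigma$. Now $\langle\lambda,\lambda'\rangle/2=\ell(\xi')P_0(\lambda)-\ell(\xi)P_0(\lambda')$ is not always zero. Hence some $\lambda$ has $P_0(\lambda)=0$ and $\ell(\xi)=1$. For $y\in\Sigma$ we get $F(y+\xi)=F(y)\ne0$ and $\ell(y+\xi)=0$, so $y+\xi\in2M$. Then $\Sigma$ cannot span $M$, a contradiction.

\emph{Case 2: $(N+M)/M$ is cyclic and non-zero.} Choose $y\in\Sigma$ with $x=y/p\notin N+M$. Then \eqref{eq:lin} holds, and $M\subset\ZZ_py+pN$. So $P_w=P_0$ for $w\in M$. Take $\lambda$ with $\xi\notin M$, so that $F(w+\xi)=0$ for $w\in M$. By \eqref{eq:F} we must have $P_0(\lambda)\ne0$. Hence $p=2$ and $F(w)=zF(2w)$ on $M$. Iterating gives $F(w)=z^kF(0)$ for all large $k$. So $z=1$ and $F=F(0)\ne0$ on $M$, which forces $\chi=1$.

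\emph{Case 3: $(N+M)/M$ is not cyclic.} Then $N\supset p^{-1}M$, and
$$F(\xi)=\varphi(0)I(P_0(\lambda)),\qquad I(w)=\int_{\ZZ_p}e(wt^2)\chi(t)\,dt.$$
Taking $\xi=y/p$ with $y\in\Sigma$, we find $w$ with $I(w)=0\ne I(p^2w)$. If $\chi$ is ramified, at most one shell $p^k\ZZ_p^\times$ contributes to $I(w)$, so this is impossible.

So $\chi$ is unramified (compare \cite{Ku} for the next computation), and $I\ne0$ on $\ZZ_p$. We have $I(w)=\frac zpI(p^2w)$ if $|w|>p$ and $p$ is odd, or if $|w|>8$ and $p=2$. For odd $p$ and $|w|=p$, the value $I(w)$ is a non-zero multiple of $g(p-z)-p(1-z)$, where $g$ is a Gauss sum of modulus $\sqrt p$. For $p=2$ and $|w|=2,4,8$, it is a non-zero multiple of
$$z-1,\qquad e(w)(2-z)+z,\qquad e(w)(2-z)+z(z-1),$$
respectively. Since $|z|=1$, only $z-1$ can vanish. Thus $p=2$ and $\chi=1$, and $P_0(\lambda)=\frac12$ whenever $\xi\in\frac12M\setminus M$. Consequently $F$ is constant on $M$.
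\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Decompose $\psi$ under the maximal compact subgroup $U$ of $T(\Ad_f)$. If the relation fails, some character $\chi_0$ that is trivial on $U\cap T(\QQ)=\cO_K^\times$ occurs. Let $\chi$ be any extension of $\chi_0^{-1}$ to $T(\Ad_f)/T(\QQ)$.

A tensor product of injective maps is injective. So Proposition~\ref{pr:rallis} and Lemma~\ref{le:split} show that $2$ splits and $\chi_2=1$. They also show that the $\chi_0$-component has the factor $\varphi_2=2\cdot1_M-1_{M/2}$ at $2$. The kernel in the lemma is a line, since none of its non-zero elements vanishes at $0$, so $M$ does not depend on $\chi_0$.

As $2$ splits, $\cO_K^\times=\{\pm1\}$, and this argument applies to every component of the even vector $\psi$. Hence $\psi=\varphi_2\otimes\psi'$. All the extensions $\chi$ are trivial on $2\in T(\QQ_2)$, so this element lies in $T(\QQ)U$. We get $\gamma\in T(\QQ)$ which has valuation one in $T(\QQ_2)$ and is a unit at all odd primes. Its trace is $\pm\frac12$ or $\pm\frac32$. Since $\chi(\gamma)=1$ and $\chi_2=1$, the odd part $\gamma'$ of $\gamma$ fixes $\psi'$.

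The function $\varphi_2$ is $(-1)^{x^2+xy+y^2}$ on $\frac12M\cong\ZZ_2^2$. It is thus an even eigenvector of a self-dual lattice. So $d$ is odd by Lemma~\ref{le:rigid}, and the quadratic form of $L|_E$ on $E[2]$ is even. By the same lemma, $\gamma'$ acts on $E[d]$ as an automorphism $g$ of $(E,0,L|_E)$, which must have order dividing~4.

If $g=\pm1$, then $\gamma'$ fixes all even sections. So for every choice of $E$ the vector $\psi$ is a multiple of $(1-\gamma)(1_M\otimes\psi')$, contradicting \eqref{eq:iso}. Hence $g$ has order~4, and the trace of $\gamma$ is zero modulo $d$. Thus $d=3$ and $K=\QQ(\sqrt{-7})$, and we may take the trace to be $\frac32$. The prime $3$ is inert, and $\Lambda_3$ is a Hermitian lattice whose determinant has valuation one. So $\epsilon_3=-1$.

Let $p$ be odd, and suppose that $\delta\in T(\QQ_p)$ preserves $\Lambda_p$ and that $N(1-\delta)$ is a unit. Then \eqref{eq:weil} shows that $\delta$ has trace $\epsilon_p$ on $\cS(\Lambda_p)$. As $N(1-\gamma)=\frac12$, the element $\gamma$ acts by $\pm1$ on the lines $\cS(\Lambda_p)$ for $p>3$. On $\cS(\Lambda_3)$, the element $\gamma^2$ is a multiple of the parity operator, which has trace one. As $N(1-\gamma^2)=\frac74$, this multiple is $-1$. So $\gamma'^2\psi'=-\psi'$, a contradiction.
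\end{proof}

\section{Examples of complete Shimura curves}\label{sec:ex}

For $K=\QQ(\zeta)$ the relation of Theorem~\ref{thm:crit} is
\begin{equation}\label{eq:three}
\psi+\zeta\psi+\zeta^2\psi=0.
\end{equation}
Write $\langle x,y\rangle=\operatorname{Tr}(h(x,y)/\sqrt{-3})$ with $h$ Hermitian. On an integral $\ZZ[\zeta]$-lattice with Pfaffian $m$, the form $h$ takes values in $\ZZ[\zeta]$ and has determinant $-m$. Then $B=(-3,m)_\QQ$, which is a division algebra exactly when $m$ is not a norm from $K$.

Let $E_\zeta=\CC/\ZZ[\zeta]$. Its odd theta function $\sigma$ satisfies $\sigma(\zeta z)=\zeta\sigma(z)$. Take a principally polarized surface $J'$ with complementary elliptic curves $E'$ and $E$ of degree $d\ge2$, where $E'$ is isogenous to $E_\zeta$. Let $v(z)$ be the restriction to $E'$ of an odd theta function of $J'$. Let $\zeta$ act rationally on $A=E_\zeta\times E'$ by $(\zeta,\zeta^{-1})$.

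The deformations of $E_\zeta\times J'$ that keep $E$ and this action form a Kuga curve $C(v)$. Here $\psi=\sigma(z_1)v(z)$, so \eqref{eq:three} says that
\begin{equation}\label{eq:gap}
\text{the coefficient of $z^k$ in $v$ vanishes for all $k\equiv1\bmod6$.}
\end{equation}
If this holds and $B$ is a division algebra, then $C(v)$ is complete and hyperelliptic. Indeed, the generic $A_t$ is simple and $d\ge2$, so the generic member is indecomposable.

We call $v(z)$ and $c\,v(az)$ \emph{equivalent}. For $d\ge4$, the class of $v$ determines $E'$, $E$ and the gluing as in Lemma~\ref{le:rigid}, and hence determines $C(v)$.

\begin{Prop}\label{pr:C3}
There is a solution of \eqref{eq:gap} with $d=4$, $j(E)=1728$ and $B=(-3,2)_\QQ$. It has the form $v=\phi(z)-\zeta\phi(\zeta^{-1}z)$, where $\phi$ is an odd theta function of degree two on $E_\zeta$.
\end{Prop}
\begin{proof}
Let $J'$ have period matrix $\left(\begin{smallmatrix}\zeta/2&1/4\\1/4&\tau/8\end{smallmatrix}\right)$, and take the characteristic $[10;10]$. Then $E'=\CC/(\ZZ+2\zeta\ZZ)$ and $E=\CC/(\ZZ+\frac\tau2\ZZ)$ have degree~4, and $h=\operatorname{diag}(1,-2)$. By \eqref{eq:cos} and the product formulas, $v$ equals, up to the normalizing factor,
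$$\theta_1\bigl(z;\tfrac\zeta2\bigr)+e(-\tfrac1{16})\,\lambda(\tau)^{1/8}\,\theta_1\bigl(z;\tfrac{\zeta+1}2\bigr).$$
The two summands belong to two lattices that contain $\ZZ[\zeta]$ with index two, and multiplication by $\zeta$ takes the first lattice to the second. So $v=\phi(z)+c\,\phi(\zeta^{-1}z)$. If $v'(0)=0$, then $c=-\zeta$ and \eqref{eq:gap} holds.

By the product formula for $\theta_1'(0)$, the condition $v'(0)=0$ prescribes for $\lambda(\tau)^{1/8}$ a certain eighth root of $(1-\lambda(\zeta))^3=-1$. This value is attained. Then $\tau$ is $\Gamma(2)$-equivalent to $1+i$, so $j(E)=1728$.
\end{proof}

We call this curve $C_3$. Now take $E'=E_\zeta$ and $d$ odd, with $v\in H^0(E_\zeta,\cO(d\cdot0))$. The group $\SL_2(\ZZ/d)$ acts on this space by the finite Weil representation, and its action on $v$ amounts to changing the gluing. The centralizer of $\zeta$ preserves \eqref{eq:gap}.

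For $d=5$ and $d=11$ the normalizer of $\langle\zeta\rangle$ preserves it too. Indeed, the orders of vanishing of sections at $0$ are $0,\dots,d-2,d$. So the eigenspace of $\zeta$ excluded by \eqref{eq:gap} is smaller than the other two.

\begin{Prop}\label{pr:C4}
In this situation with $d=5$, there are exactly two classes of solutions of \eqref{eq:gap}. They define the same curve $C_4$, which has $j(E)=255^3$ and $B=(-3,5)_\QQ$.
\end{Prop}
\begin{proof}
The odd sections form the three-dimensional icosahedral representation. For $E=\CC/(\ZZ+\ZZ\tau)$, the coordinates of $v$ are
$$x_k=\sum_{n\equiv k\ (5)}e(n^2\tau/10),\qquad k=0,1,2.$$
Six vertices of the icosahedron are the linear forms $\sqrt5\,x_0$ and $x_0+2e(k/5)x_1+2e(-k/5)x_2$.

Condition \eqref{eq:gap} is one linear equation, stable under the normalizer $S_3$ of a rotation of order three. So it is given by the sum of the vertices of a face. Changing the gluing, we may take the face formed by $\sqrt5\,x_0$ and $k=2,3$. With $a=2x_1/x_0$ and $b=2x_2/x_0$, the equation is
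$$a+b=s,\qquad s=(3+\sqrt5)/2.$$
It has a solution, since $a+b=\theta_3(\tau/5)/\theta_3(5\tau)-1$ takes every value in $(0,4)$ on the imaginary axis.

With $p=ab$, Ramanujan's identities \cite[Ch.~19, Entries 10 and 13]{Be} read
$$a^5+b^5=p(p^2-2p+8),\qquad 256\lambda(1-\lambda)=p(4-p)^5/(1+p)^5.$$
The first gives $p^3-(2+5s)p^2+(8+5s^3)p-s^5=0$, so there are at most six solutions $[v]$. The product of this cubic with its Galois conjugate is $(1+p)^5-p(4-p)^5$. Hence $256\lambda(1-\lambda)=1$ and $j(E)=255^3$. By Lemma~\ref{le:rigid}, $S_3$ acts freely on the solutions. They therefore form one orbit, consisting of two classes.

Finally, $\Lambda=\ZZ[\zeta]^2$ with $h=\operatorname{diag}(1,-5)$. The map $(x,y)\mapsto(2\bar x-5\bar y,\bar x-2\bar y)$ is a symplectic automorphism of $\Lambda$ that inverts $\zeta$. It preserves the family $A_t$ and the unique $\zeta$-invariant semicharacter with values $\pm1$. Together with $\zeta$ it induces all of $S_3$, so the six solutions give the same curve.
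\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
The four curves are hyperelliptic by Propositions~\ref{pr:C1}, \ref{pr:C2}, \ref{pr:C3} and~\ref{pr:C4}. Their fixed parts are zero or have CM, so they are Shimura curves. It remains to see that no generic member has an automorphism with square $-1$. For $C_1$ the endomorphism algebra is $M_3(\QQ)$. For $C_2$ and $C_4$ the fixed part has CM by $\QQ(\sqrt{-7})$. For $C_3$ we have $K=\QQ(\zeta)$.
\end{proof}

\begin{Rem}
For $C_3$ and $C_4$, the functions $-2(\log v)''$ are equianharmonic cases of two-gap elliptic potentials found by Treibich and Verdier \cite{TV} and by Smirnov \cite{Sm}.
\end{Rem}

\section{Non-existence of further complete Kuga curves}\label{sec:non}

We return to a complete hyperelliptic Kuga curve $C$, with the notation of Section~\ref{sec:crit}.

\begin{Prop}\label{pr:i}
If $K=\QQ(i)$, then $C\subset\cP$.
\end{Prop}
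\begin{proof}
Theorem~\ref{thm:crit} gives $i\psi=-\psi$. By Lemma~\ref{le:rigid}, $i$ preserves $\Lambda$ and acts on $E[d]$ as an automorphism $g$ of $E$. If $g^2=-1$, then $(i,g)$ is an automorphism of $J_t$ with square $-1$. Otherwise $g^2+1\in d\operatorname{End}(E)$ forces $d=2$ and $g=\pm1$. Then $i$ acts as $-1$ on all of $\cS(\Lambda)$, contradicting \eqref{eq:iso}.
\end{proof}

From now on $K=\QQ(\zeta)$, and \eqref{eq:three} holds.

\begin{Lemma}\label{le:nog}
There is no $g\in\operatorname{End}(E)\otimes\QQ$ with $g^3=1$ such that $\gamma=(\zeta,g)$ satisfies $\vartheta+\gamma\vartheta+\gamma^2\vartheta=0$.
\end{Lemma}
\begin{proof}
The fixed locus of $\gamma$ in $\HH_3$ is connected of dimension two. In the adelic description, the action of $\gamma$ on theta functions is constant along it. So the relation persists there, and gives $\vartheta(0)=0$. We obtain a hyperelliptic Kuga surface different from $\cP$, contradicting Corollary~\ref{cor:dim2}.
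\end{proof}

Put $\Lambda_j=\zeta^j\Lambda$ and $\psi_j=\zeta^j\psi$, with semicharacters $\alpha_j$. The intersection $\Lambda'$ and the sum $\tL$ of any two of the $\Lambda_j$ are $\ZZ[\zeta]$-lattices independent of the pair. By \eqref{eq:three} the $\psi_j$ are not orthogonal, so the $\alpha_j$ agree on $\Lambda'$.

\begin{Prop}\label{pr:lattice}
One of the following holds.
\begin{enumerate}
\item $\Lambda$ is $\zeta$-stable, and $\psi$ is not an eigenvector of $\zeta$.
\item $d=4$, the lattice $\tL$ is integral with Pfaffian $2$, and $\psi=\varphi-\zeta\varphi$ for an even eigenvector $\varphi$ of $\tL$.
\end{enumerate}
\end{Prop}
\begin{proof}
Suppose first that the pairing $\Lambda_0/\Lambda'\times\Lambda_1/\Lambda'\to\QQ/\ZZ$ is perfect. This includes the case that $\Lambda$ is stable. Then $\Lambda'^\vee/\Lambda'$ is the $\zeta$-stable orthogonal sum of $\tL/\Lambda'$ and a copy of $\Lambda^\vee/\Lambda$. Accordingly $\cS(\Lambda')=U_1\otimes U_2$ and $\zeta=\zeta_1\otimes\zeta_2$ with $\zeta_k^3=1$. Moreover $\cS(\Lambda)=\varphi\otimes U_2$ for a vector $\varphi$, and we write $\psi=\varphi\otimes\psi'$ and $\vartheta=\varphi\otimes\vartheta'$.

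Suppose that $\psi'$ is an eigenvector of $\zeta_2$. Lemma~\ref{le:rigid} gives $g$ with $f\circ g=\zeta_2\circ f$, and $g^3=1$ after a change of sign if $d=2$. Then $\vartheta'$ is an eigenvector of $\zeta_2\otimes g$. Restriction to $A$ shows that its eigenvalue is that of $\psi'$. So \eqref{eq:three} extends to $\vartheta$, contradicting Lemma~\ref{le:nog}.

Thus $\psi'$ involves at least two eigenvalues. By \eqref{eq:three}, $\varphi$ involves only one. Hence $\zeta$ preserves $\cS(\Lambda)$ and $\Lambda$, and (1) holds.

Now suppose that the pairing is not perfect. Take $\lambda\in\Lambda_1\setminus\Lambda'$ pairing integrally with $\Lambda_0$, and hence with $\tL$. The vector
$$(\rho(\lambda)-\alpha_1(\lambda))\psi_0=-(\rho(\lambda)-\alpha_1(\lambda))\psi_2$$
is non-zero by Lemma~\ref{le:rigid}. It is an eigenvector for both $\Lambda_0$ and $\Lambda_2$, so $\tL$ is integral. Its Pfaffian is $m=d/n$, where $n=[\tL:\Lambda]\ge2$. As $m$ is not a norm, $m=2$ or $m\ge5$.

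Decompose the $\psi_j$ under $\tL$. Any two of the $\alpha_j$ have exactly one common extension to $\tL$. So by \eqref{eq:three}, $\psi$ has at most two components. By Lemma~\ref{le:rigid} it has exactly two, and then $\psi=\varphi-\zeta\varphi$ for one of them, $\varphi$. The $n$ translates of $[\psi]$ under $\tL$ are thus collinear points of the elliptic normal curve $f(E)$, of degree at least four. Hence $n=2$. If $m=2$, we have (2).

If $m\ge5$, write $\vartheta=\vartheta_1+\vartheta_2$ for the corresponding decomposition. The $\vartheta_k$ define embeddings $f_k$ of $E/(\tL/\Lambda)$ as elliptic normal curves of degree $m$. We have $\zeta f_1(0)=f_2(0)$, so the images of $\zeta f_1$ and $f_2$ share $m^2$ points and coincide. Thus $\zeta f_1=f_2g$ for an automorphism $g$. It acts as $\zeta$ on the $m$-torsion, so $g^3=1$. For $\gamma=(\zeta,g)$, the function $\gamma\vartheta_1$ is a multiple of $\vartheta_2$, and restriction to $A$ gives $\vartheta=\vartheta_1-\gamma\vartheta_1$. This contradicts Lemma~\ref{le:nog}.
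\end{proof}

\begin{Lemma}\label{le:point}
In case (2), $C=C_3$. In case (1), suppose that $h$ is not divisible by $\sqrt{-3}$ on $\Lambda$. Then $d$ is odd, and $C=C(v)$ for a solution $v\in H^0(E_\zeta,\cO(d\cdot0))$ of \eqref{eq:gap}.
\end{Lemma}
\begin{proof}
In both cases $h$ is primitive on $\Lambda'$. In case (1) this follows from $\langle\Lambda,\Lambda\rangle=\ZZ$ and the hypothesis. In case (2) it could only fail if $\Lambda'/2\tL$ were the radical of $\tL/2\tL$. But then $\langle\,,\rangle$ would be even on $\Lambda$, which contains $\Lambda'$ with index two.

So $h$ represents one of $\pm1$ on $\Lambda'$ at all places. By Hasse--Minkowski and strong approximation for $G$, it does so globally, by a vector $x_0$. Choose $t$ for which $x_0$ spans a complex line over $K\otimes\RR$. Then $\ZZ[\zeta]x_0$ splits off, and $J_t=E_\zeta\times J'$. The semicharacter is $\zeta$-invariant on the first factor, hence odd there. So $C=C(v)$.

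In case (2), $v$ has the form given in Proposition~\ref{pr:C3}. The three possible functions $\phi$ are permuted by $\zeta$, so $v$ is unique up to equivalence.

In case (1), $E'=E_\zeta$ and $\alpha$ is $\zeta$-invariant on its lattice. If $d$ were even, $\alpha$ would be an invariant character there, hence trivial. The quadratic form on $J'[2]$ would then vanish on the Lagrangian $E'[2]$, although it is odd.
\end{proof}

It remains to bound $d$. We do this by counting the solutions of \eqref{eq:gap} for all $d$ at once.

\begin{Prop}\label{pr:count}
Among the functions $v\ne0$ of Section~\ref{sec:ex} that satisfy \eqref{eq:gap}, at most four classes are not eigenfunctions of $z\mapsto\zeta z$.
\end{Prop}
\begin{proof}
Since $v'(0)=0$ and $v\ne0$, the surface $J'$ is a Jacobian, and $E'$ is tangent to the curve at a Weierstrass point. So $-2(\log v)''$ is a two-gap potential \cite{DMN}. This means that, for a suitable additive constant, $w=-(\log v)''+\mathrm{const}$ satisfies Novikov's equation
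\begin{equation}\label{eq:nov}
w''''-20ww''-10w'^2+40w^3+aw+b=0
\end{equation}
with constants $a,b$. The two-soliton Wronskian $\sinh z-\zeta^{-1}\sinh\zeta z$ also satisfies \eqref{eq:gap} and \eqref{eq:nov}. It is neither an eigenfunction nor a theta function. So it suffices to bound by five the number of classes of odd solutions of these two conditions that are not eigenfunctions.

By \eqref{eq:nov}, the zero of $v$ at the origin has order three. Write
$$v=z^3\exp\Bigl(\sum_{j\ge1}p_jz^{2j}\Bigr)=z^3\sum_{j\ge0}c_jz^{2j}.$$
Then $w=3z^{-2}+\sum_{j\ge2}r_jz^{2j-2}$, with $r_j=-2j(2j-1)p_j$. Equation \eqref{eq:nov} gives $a=-280r_2$, and expresses each $r_j$ with $j\ge6$ as a weighted homogeneous polynomial in $r_2,\dots,r_5$. The first cases are
\begin{align*}
39r_6&=11r_2r_4+r_3^2-r_2^3,\\
153r_7&=26r_2r_5+15r_3r_4-3r_2^2r_3,\\
1938r_8&=5(45r_2r_6+32r_3r_5+15r_4^2-3r_2^2r_4-3r_2r_3^2),\\
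798r_9&=68r_2r_7+53r_3r_6+49r_4r_5-3r_2^2r_5-6r_2r_3r_4-r_3^3,\\
1449r_{10}&=95r_2r_8+78r_3r_7+72r_4r_6+35r_5^2\\
&\quad-3r_2^2r_6-6r_2r_3r_5-3r_2r_4^2-3r_3^2r_4,\\
2415r_{11}&=126r_2r_9+107r_3r_8+99r_4r_7+95r_5r_6\\
&\quad-3r_2^2r_7-6r_2r_3r_6-6r_2r_4r_5-3r_3^2r_5-3r_3r_4^2.
\end{align*}
Condition \eqref{eq:gap} gives $c_2=c_5=c_8=c_{11}=0$. If $p_1=0$, then $p_2=p_5=0$ and $c_8=-11p_4^2/1938$. So $p_j=0$ for $3\nmid j$, and $v$ is an eigenfunction.

We may therefore rescale to $p_1=1$. Put $X=p_3$ and $Y=p_4$. Then $c_2=c_5=0$ gives $p_2=-\frac12$ and $p_5=-Y-\frac1{20}$, so $(X,Y)$ determines $v$. The recursion yields
\begin{align*}
2821728\,c_8&=112(90X-13Y)(30X+11Y)\\
&\quad-24(8220X+5191Y)+12015,\\
2124694\,c_{11}&=45X(30X+17Y)(30X+11Y)+(\text{degree}\le2).
\end{align*}
In the coordinates $x=90X-13Y$ and $y=30X+11Y$, the first polynomial is $112xy+\frac{12}{23}(2177x-19135y)+12015$. The signs of its coefficients show that it is irreducible. The leading forms show that it does not divide $c_{11}$, and that the two curves meet at infinity. By B\'ezout's theorem they have at most five common affine points.
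\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{le:r1}, Propositions~\ref{pr:r3} and~\ref{pr:r2} and Corollary~\ref{cor:dim2} reduce us to a complete curve $C\not\subset\cP$. By Theorem~\ref{thm:crit} and Proposition~\ref{pr:i}, $K=\QQ(\zeta)$. By Lemma~\ref{le:point}, we may assume that we are in case (1) of Proposition~\ref{pr:lattice}.

Suppose first that $h$ is not divisible by $\sqrt{-3}$. Then $C=C(v)$, where $v$ is not an eigenfunction and $d$ is odd and not a norm. So $d=5$, $d=11$ or $d\ge15$. If $d=5$, then $C=C_4$.

Otherwise, a subgroup of $\SL_2(\ZZ/d)$ of order greater than 12 normalizes $\langle\zeta\rangle$ and preserves \eqref{eq:gap}. For $d=11$ we take the normalizer, of order~24. For $d\ge15$ we take the norm one units of $\ZZ[\zeta]/d$. The quadratic form of $L|_E$ is even, so the stabilizer of $[v]$ has order at most~4 by Lemma~\ref{le:rigid}. The orbit of $[v]$ thus has more than three elements.

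An equivalence between two of these preserves the lattice $\ZZ[\zeta]$, so each class contains at most three of them. We obtain at least two classes of degree $d$. With the class of $C_3$ and the two classes of $C_4$, this makes five, contradicting Proposition~\ref{pr:count}.

Finally, suppose that $h$ is divisible by $\sqrt{-3}$. Its Gram matrix has diagonal entries in $3\ZZ$ and an off-diagonal entry $\sqrt{-3}\,\beta$, where $\beta$ is prime to 3. Hence $d\equiv3\bmod9$, and $\zeta$ acts trivially on the 3-part of $\Lambda^\vee/\Lambda$. Project $\vartheta$ onto the invariants of a subgroup of order three in this 3-part. The result is the theta function of an isogenous family of ppav, with a $\zeta$-stable lattice of type $(1,d/3)$, and it still satisfies \eqref{eq:three}. By the case just treated, $d/3=5$. This contradicts $d\equiv3\bmod9$.
\end{proof}

\end{document}
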